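\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ci}{\tilde\chi}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ave}{ave}
\DeclareMathOperator{\Span}{Span}
\allowdisplaybreaks

\title{Multilinear singular integrals of critical rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $n$-linear operators $T_k$ of rank $k$ are known to be bounded when $k<\frac{n+1}{2}$. We prove $L^p$ estimates at the critical rank $k=\frac{n+1}{2}$, in the open local $L^2$ range, for all non-degenerate operators given by a Calder\'on--Zygmund kernel and by rational linear forms with no quadratic modulation symmetry. The first example is a five-linear operator associated to six points of the plane that do not lie on a conic. The corresponding statement for general symbols is false.

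The proof gives a sparse bound. From it we deduce mixed-norm, multiple vector-valued and singular Brascamp--Lieb inequalities at the critical rank.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the operators
\begin{equation}\label{eq:Tk}
T_k(f_1,\ldots,f_n)(x)=\int_{\R^{d(n-k)}}f_1(x+\gamma_1\cdot t)\cdots f_n(x+\gamma_n\cdot t)\,K(t)\,dt,\qquad x\in\R^d .
\end{equation}
Here $t=(t_1,\ldots,t_{n-k})$ with $t_i\in\R^d$, each $\gamma_j$ is a vector in $\R^{n-k}$, and $\gamma_j\cdot t=\sum_i\gamma_{j,i}t_i$. The kernel $K$ is of Calder\'on--Zygmund type: $\hat K$ is a bounded function with $|\partial^\alpha\hat K(\eta)|\le C_\alpha|\eta|^{-|\alpha|}$ for all $\alpha$.

Put $\gamma_{n+1}=0$ and $\ell_j(x,t)=x+\gamma_j\cdot t$, and identify $\ell_j$ with the vector $(1,\gamma_j)$. The symbol of the form $\Lambda(f_1,\ldots,f_{n+1})=\int T_k(f_1,\ldots,f_n)f_{n+1}$ is singular along
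\[
\Gamma=\Big\{\xi\in(\R^d)^{n+1}:\ \sum_j\xi_j\ell_j=0\Big\}.
\]
We call $T_k$ \emph{non-degenerate} if any $n-k+1$ of the $\ell_j$ are linearly independent. Equivalently, $\Gamma$ is a graph over any $k$ of the variables $\xi_j$. The number $k$ is the \emph{rank} of the operator.

Paraproducts have rank $0$, and the bilinear Hilbert transform of Lacey and Thiele \cite{LT} has rank $1$. Muscalu, Tao and Thiele \cite{MTT} bounded every non-degenerate operator with
\begin{equation}\label{eq:sub}
k<\frac{n+1}{2},
\end{equation}
and they allowed any symbol of Mikhlin type relative to $\Gamma$. The same restriction governs the fractional rank theorem of Demeter, Pramanik and Thiele \cite{DPT}, and the vector-valued, mixed-norm and Brascamp--Lieb estimates of Benea and Muscalu \cite{BM}. It comes from a count. If each function consists of $M$ wave packets of amplitude $M^{-1/2}$, then as many as $M^k$ tuples interact, with total size $M^{k-(n+1)/2}$. At the \emph{critical rank} $k=\frac{n+1}2$ this does not decay, and the sum over dyadic $M$ diverges.

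The critical case is singled out in \cite{DPT} as lying beyond the available techniques. One obstacle is that a relation $\sum_jc_j\ell_j^2=0$ makes $\Lambda$ invariant under the quadratic modulations $f_j\mapsto e^{ic_j|x|^2}f_j$. As noted in \cite{DPT}, examples of Gowers and Wolf \cite{GW} show that such a relation need not exist. It always exists for $n=3$, $k=2$, the case of the trilinear Hilbert transform. That operator was recently bounded, for the slopes $1,2,3$, in \cite{OAI}; see also \cite{Hu}. For the higher multilinear Hilbert transforms there are improvements over the trivial bound for truncations \cite{Tao,DKT}. To our knowledge, no non-degenerate system with $n\geq4$ that violates \eqref{eq:sub} was known to give a bounded operator for all Calder\'on--Zygmund kernels.

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $d\ge1$, $k\geq 3$ and $n+1=2k$. Suppose that $T_k$ is non-degenerate, that the $\gamma_j$ have rational entries, and that the quadratic forms $\ell_1^2,\ldots,\ell_{n+1}^2$ on $\R^k$ are linearly independent. Then
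\[
\|T_k(f_1,\ldots,f_n)\|_{L^{p_{n+1}'}(\R^d)}\lesssim\prod_{j=1}^n\|f_j\|_{L^{p_j}(\R^d)}
\]
whenever $2<p_1,\ldots,p_{n+1}\le\infty$ and $\sum_{j=1}^{n+1}1/p_j=1$.
\end{theorem}

For $k\ge3$, non-degeneracy and the independence of the squares hold outside a proper algebraic set of coefficients. For $k=3$ they say that the six points $\gamma_j\in\R^2$ have no three on a line and do not lie on a conic. One example is
\[
\int_{\R^2}f_1(x+t)f_2(x+u)f_3(x+t+u)f_4(x+2t+3u)f_5(x+3t+2u)K(t,u)\,dt\,du .
\]

Theorem \ref{thm:main} follows from a domination by a maximal function. For a cube $I$ put $\ci_I(x)=(1+\dist(x,I)/\operatorname{side}(I))^{-100d}$ and
\[
\ave^r_If=\Big(\frac1{|I|}\int|f|^r\ci_I\Big)^{1/r},\qquad
\mathcal M_r(f_1,\ldots,f_{n+1})(x)=\sup_{I\ni x}\prod_j\ave_I^rf_j .
\]

\begin{theorem}\label{thm:FS}
Under the hypotheses of Theorem \ref{thm:main}, for every $r>2$,
\[
|\Lambda(f_1,\ldots,f_{n+1})|\lesssim\int_{\R^d}\mathcal M_r(f_1,\ldots,f_{n+1})(x)\,dx .
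\]
\end{theorem}

This carries the estimates of \cite{BM} to the critical rank, in the local $L^2$ range. Below, $L^P_{\R^d}$ and $L^R_{\mathcal W}$ are iterated Lebesgue spaces, $\mathcal W$ is a finite product of $\sigma$-finite measure spaces, and relations between multi-indices are read componentwise.

\begin{theorem}\label{thm:app}
Under the hypotheses of Theorem \ref{thm:main} the following hold.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item If $2<P_j,R_j\le\infty$ and $\sum_j1/P_j=\sum_j1/R_j=1$, then
\[
\int_{\mathcal W}|\Lambda(f_1(\cdot,w),\ldots,f_{n+1}(\cdot,w))|\,dw\lesssim\prod_j\|f_j\|_{L^{P_j}_{\R^d}L^{R_j}_{\mathcal W}} .
\]
\item Let $L_j:\R^d\to\R^{d_j}$ be surjective linear maps and $2<p_j\le\infty$. If $\dim V\le\sum_j\dim(L_jV)/p_j$ for all subspaces $V$, with equality for $V=\R^d$, then
\[
|\Lambda(f_1\circ L_1,\ldots,f_{n+1}\circ L_{n+1})|\lesssim\prod_j\|f_j\|_{L^{p_j}(\R^{d_j})} .
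\]
\end{enumerate}
\end{theorem}

Unlike the results under \eqref{eq:sub}, these are not multiplier theorems. Kesler \cite{Kes} found unbounded symbols for $k\ge\frac{n+3}2$, and the usual chirp examples already produce them at the critical rank.

\begin{proposition}\label{prop:symbol}
Let $d=1$, $n+1=2k$, and let $\Gamma$ be non-degenerate. If $1\le p_j\le\infty$ and $\sum_j1/p_j=1$, there is a symbol $m$ on $\{\sum_j\xi_j=0\}$ with $|\partial^\alpha m(\xi)|\lesssim_\alpha\dist(\xi,\Gamma)^{-|\alpha|}$ whose form is unbounded on $\prod_jL^{p_j}$.
\end{proposition}

So a proof of Theorem \ref{thm:main} cannot replace the interactions of wave packets by their absolute values. We gain a power of $M$ by combining two facts.
\begin{itemize}[leftmargin=15pt]
\item At a single scale there is cancellation (Proposition \ref{prop:single}). For bounded functions on finite groups, control by Fourier coefficients is due to Gowers and Wolf \cite{GW}, with polynomial bounds due to Manners \cite{Man1,Man2}. We need it for functions that are only in $L^2$, and prove this by a sum-product argument in phase space. Replacing a function by a dual object is the ``stashing'' of \cite{Man2}. The Balog--Szemer\'edi--Gowers theorem is applied to ambiguity functions, as in Gowers's treatment of the $U^3$ norm and in \cite{AD}.
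\item Above a given point, few scales can come close to saturating the count (Proposition \ref{prop:count}). Apart from a small error, the other scales behave like a paraproduct. Here we use Rudin's inequality in the manner of Chang \cite{Ch} and Shkredov--Yekhanin \cite{SY}. The fact that combinations of few frequencies occupy few scales is also used in \cite{OAI}, as is a separation of square-summable errors from coherent components. We use no result of that paper, and no inverse theorem for Gowers norms.
\end{itemize}

We do not treat systems with a quadratic symmetry, or ranks above the critical one. Rationality can be weakened (Section \ref{sec:remarks}), but we do not reach almost every real system.

The operator $T_k$ is studied in Section \ref{sec:study}. After the discretization in Section \ref{sec:intro}, the two facts above are proved in Sections \ref{sec:single} and \ref{sec:count}, and combined into a local estimate in Section \ref{sec:local}. Section \ref{sec:remarks} contains the proof of Proposition \ref{prop:symbol}. Theorems \ref{thm:main}, \ref{thm:FS} and \ref{thm:app} are deduced in Section \ref{sec:app}.

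\section{A study of $T_k$ at the critical rank}\label{sec:study}

We assume the hypotheses of Theorem \ref{thm:main}, write $N=n+1=2k$, and fix $r$, which we may take in $(2,4]$. Thus $(x,t)\in(\R^d)^k$, and any $k$ of the $\ell_j$ form a basis. Frequency vectors are measured in the maximum norm, and $e(y)=e^{2\pi iy}$. Constants may depend on $d$, $r$, the $\gamma_j$ and $K$.

\subsection{Tiles and trees}\label{sec:intro}

Let $C_0$ be large, depending on the $\gamma_j$. A Littlewood--Paley decomposition gives $K=\sum_{s\in\Z}K_s$, with $\hat K_s$ supported in $C_02^s\le|\eta|\le4C_02^s$. Let $\chi$ be a Schwartz function on $\R^d$ whose integer translates sum to $1$, with $\hat\chi$ supported in $[-1,1]^d$. We say that the dyadic cube $I=c_I+2^{-s}[0,1)^d$ has \emph{scale} $s$, and write $h^I(y)=h(c_I+2^{-s}y)$. Define
\[
\lambda_I(h_1,\ldots,h_N)=\frac1{|I|}\iint\chi(2^s(x-c_I))K_s(t)\prod_jh_j(\ell_j(x,t))\,dt\,dx
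=\int\Psi_I(u)\prod_jh_j^I(\ell_j(u))\,du .
\]
The functions $\Psi_I$ lie in a bounded subset of the Schwartz space. For Schwartz inputs, $\Lambda(f)=\sum_s\sum_{I\text{ of scale }s}|I|\lambda_I(f)$. For other inputs this series defines $\Lambda$; the estimates below show that it converges absolutely. As in \cite{BM}, everything rests on a local estimate.

\begin{theorem}\label{thm:local}
Let $\cD$ be a finite family of dyadic subcubes of a dyadic cube $I_0$. If $\ave_I^rf_j\le1$ for all $j$ and all $I\in\cD\cup\{I_0\}$, then
\[
\sum_{I\in\cD}|I|\,|\lambda_I(f_1,\ldots,f_N)|\lesssim|I_0| .
\]
\end{theorem}

Until the end of Section \ref{sec:local} we fix such data. After mollifying, we may assume that each $\hat f_j$ has compact support.

A \emph{tile} is a pair $P=(I,\nu)$, where $I=I_P\in\cD$ has scale $s$ and $\nu\in2^s\Z^d$. Fix a smooth $\psi$ supported in $[-1,1]^d$ whose integer translates sum to $1$. Define $f_P$ by $\hat f_P(\xi)=\hat f(\xi)\psi(2^{-s}(\xi-\nu))$, so that $f=\sum_{I_P=I}f_P$ for each $I$.

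Let $\pi_j(\eta_0,\eta')=\eta'-\eta_0\gamma_j$ for $(\eta_0,\eta')\in\R^d\times(\R^d)^{k-1}$; this map annihilates $\R^d\ell_j$. A tuple of tiles $P_j=(I,\nu_j)$ with a common cube is \emph{resonant} if $\eta=\sum_j\nu_j\ell_j$ satisfies
\begin{equation}\label{eq:res}
|\eta|\le5C_02^s,\qquad|\pi_j\eta|\ge\tfrac12C_02^s\quad\text{for all }j .
\end{equation}
By the Fourier supports of $\chi$ and $K_s$, only resonant tuples contribute to $\lambda_I$.

\begin{lemma}\label{lem:res}
Any $k$ tiles of a resonant tuple determine the others up to $O(1)$ choices. Moreover, there is $C_1\geq10$ with the following property. Suppose that $\zeta\in\Gamma$ and $|\nu_i-\zeta_i|\le4\cdot2^s$ for all $i$ in a set $A$ of $k$ indices. Then $|\nu_j-\zeta_j|\le C_12^s$ for all $j$, and $|\nu_j-\zeta_j|\ge10\cdot2^s$ for at least two $j\notin A$.
\end{lemma}

\begin{proof}
We have $\eta=\sum_j(\nu_j-\zeta_j)\ell_j$. The first claim and the upper bound hold because the remaining $k$ forms are a basis. If $|\nu_j-\zeta_j|<10\cdot2^s$ for all $j\ne j_0$, then $|\pi_{j_0}\eta|\lesssim2^s$ with a constant independent of $C_0$. This contradicts \eqref{eq:res}.
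\end{proof}

Choose $\theta$ on $\R^d$ with $\theta(y)\approx(1+|y|)^{-1000d}$, $|\partial^\alpha\theta|\lesssim\theta$, and $\hat\theta$ supported in $[-1,1]^d$. It can be obtained by convolving this power weight with a nonnegative band-limited Schwartz function. Put
\[
\|h\|_I=\|\theta h^I\|_2,\qquad F_j(P)=\|(f_j)_P\|_{I_P} .
\]
The $j$-tiles are the finitely many tiles with $F_j(P)\neq0$. For tiles with a common cube $I$, the functions $\theta (f_j)_P^I$ have spectra of bounded size and bounded overlap. So if $h=\sum_{P\in S}(f_j)_P$ for a set $S$ of such tiles, Plancherel's theorem and Bernstein's inequality give
\begin{equation}\label{eq:pieces}
\|h\|_I^2\lesssim\sum_{P\in S}F_j(P)^2,\qquad\|\theta h^I\|_r\lesssim\sum_{P\in S}F_j(P),\qquad
\big\|\widehat{\theta^2h^I}\big\|_\infty\lesssim\max_{P\in S}F_j(P).
\end{equation}

A \emph{top} is a pair $T=(J_T,\xi_T)\in\cD\times\R^d$. The \emph{tree} with this top consists of the tiles $(I,\nu)$ with $I\subset J_T$ and $|\nu-\xi_T|\le C_12^s$. Such a tile is \emph{central} for $T$ if $|\nu-\xi_T|<3\cdot2^s$, and \emph{lacunary} otherwise. The next lemma is the standard size decomposition \cite{LT,MTT}. We include a proof for the present definitions.

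\begin{lemma}\label{lem:size}
One can assign to each $j$-tile $P$ an integer \emph{level} $a\ge0$ and a top $T(P)$, in a family $\mathcal F_{j,a}$, whose tree contains $P$, so that:
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item for every top $T$, the tiles of level at least $a$ that are lacunary for $T$ satisfy $\sum|I_P|F_j(P)^2\lesssim2^{-2a}|J_T|$; in particular $F_j(P)\lesssim2^{-a}$ at level $a$;
\item $\sum_{T\in\mathcal F_{j,a}}|J_T|\lesssim2^{2a}|I_0|$.
\end{enumerate}
Also, $\sum_{I_P=I}F_j(P)^2\lesssim1$ for each $I\in\cD$.
\end{lemma}

\begin{proof}
We drop the index $j$. By duality, $c_P:=|I|^{1/2}F(P)$ equals $\langle f,\phi_P\rangle$, where $\hat\phi_P$ is supported in $|\xi-\nu|\le2^s$ and $|\phi_P|\lesssim|I|^{-1/2}\ci_I^{10}$.

Consider a set of tiles with cubes inside some $J\in\cD\cup\{I_0\}$, and put $Y=\sum c_P^2$. Let $w=(1+\|x-c_J\|_{\ell^2}^2/\operatorname{side}(J)^2)^{100d}$. Then $\|f/w\|_2^2\lesssim|J|$. Since $w$ is a polynomial, $w\phi_P$ keeps the frequency support of $\phi_P$, and $|w\phi_P|\lesssim|I|^{-1/2}\ci_I^8$. Write $Y=\langle f/w,\sum c_Pw\phi_P\rangle$, apply Cauchy--Schwarz, and expand the square. Pairs at equal scales contribute $O(Y)$, so
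\begin{equation}\label{eq:TT}
Y^2\lesssim|J|(Y+Z),\qquad Z=\sum F(P)F(P')\int_{I'}\ci_I .
\end{equation}
The last sum is over pairs of scales $s<s'$ whose frequency supports meet.

Fix an integer $B$ with $2^B\ge8C_1$. We have $Z=0$ for tiles with a common cube, and also for the lacunary tiles of one top whose scales are congruent modulo $B$. This proves the last assertion, and (i) for $a=0$.

Now suppose that the remaining tiles satisfy $\sum c_P^2\le\lambda^2|J_T|$ over the lacunary tiles of every top. Each such tile falls in one of $2dB$ classes, specified by $s$ modulo $B$ and by a signed coordinate vector $v$ with $(\nu-\xi_T)\cdot v\ge3\cdot2^s$. We treat the classes in turn. As long as some top has class sum at least $\lambda^2|J_T|/(8dB)$, select such a top with $\xi_T\cdot v$ maximal. Call the tiles in that sum $T^*$, and remove the whole tree. At the end, the remaining tiles satisfy the bound with $\lambda/2$. Iterating defines the levels. It remains to show that $\lambda^2\sum|J_T|\lesssim|I_0|$ for the tops selected in one class.

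Suppose that $P\in T^*$, $P'\in T'^*$, $s<s'$ and $|\nu-\nu'|\le\frac32 2^{s'}$. Then $|\xi_T-\nu'|\le2\cdot2^{s'}$, so $(\xi_T-\xi_{T'})\cdot v>0$ and $T$ was selected before $T'$. Since $P'$ was not removed with $T$, we have $I'\cap J_T=\emptyset$. This applies to each pair in $Z$. It also applies to any two tiles $P',P''$ of different scales that are paired with the same $P$. Hence, for fixed $P$, the cubes $I'$ have bounded overlap and lie outside $J_T$. Therefore
\[
Z\lesssim\lambda^2\sum_T\sum_{P\in T^*}\int_{\R^d\setminus J_T}\ci_{I_P}\lesssim\lambda^2\sum_T|J_T|\lesssim Y .
\]
Now \eqref{eq:TT} with $J=I_0$ gives the claim.
\end{proof}

\subsection{The single-scale estimate}\label{sec:single}

Consider the form without a kernel,
\[
\Phi(g_1,\ldots,g_N)=\int_{(\R^d)^k}\prod_jg_j(\ell_j(u))\,du .
\]
Splitting the forms into two bases and applying Cauchy--Schwarz gives $|\Phi(g)|\lesssim\prod_j\|g_j\|_2$. We show that this is far from sharp if one function is spread out in space and one is spread out in frequency.

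\begin{proposition}\label{prop:single}
There is $c>0$ with the following property. If $\|g_j\|_2\le1$ for all $j$, and $\|g_{j_0}\|_r\le1$ and $\|\hat g_{j_1}\|_\infty\le\delta$ for some indices $j_0,j_1$, then $|\Phi(g)|\lesssim\delta^c$.
\end{proposition}

Split the indices into two sets $A,B$ of size $k$, and write $\ell_j=\sum_{i\in A}S_{ji}\ell_i$ for $j\in B$. On $\Gamma$ we then have $\xi_j=\sum_{i\in A}S'_{ji}\xi_i$, where $S'=-(S^T)^{-1}$. By non-degeneracy, no entry of $S$ or $S'$ vanishes. For $i,i'\in A$ and $j,j'\in B$, define the cross-ratios
\begin{equation}\label{eq:cross}
\rho=\frac{S_{ji}S_{j'i'}}{S_{ji'}S_{j'i}},\qquad\rho'=\frac{S'_{ji}S'_{j'i'}}{S'_{ji'}S'_{j'i}} .
\end{equation}
The next lemma is the only place where we use rationality or the independence of the squares.

\begin{lemma}\label{lem:cross}
For some choice of indices, there is a polynomial with integer coefficients that vanishes at exactly one of $\rho,\rho'$.
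\end{lemma}

\begin{proof}
The cross-ratios are rational, so it suffices to find $\rho\ne\rho'$. If there were no such pair, then $S'_{ji}=\alpha_jS_{ji}\beta_i$ for some nonzero numbers $\alpha_j,\beta_i$. The identity $S^TS'=-\mathrm{Id}$ would become $\sum_{j\in B}\alpha_j\ell_j^2+\sum_{i\in A}\beta_i^{-1}\ell_i^2=0$.
\end{proof}

We also use two standard facts from additive combinatorics.
\begin{itemize}[leftmargin=15pt]
\item \emph{Paths of length three} \cite[Corollary 6.20]{TV}. If a bipartite graph $\mathcal G\subset E\times E'$ has density at least $\alpha$, there are $X\subset E$ and $Y\subset E'$, of density $\gtrsim\alpha^{C}$, such that every pair in $X\times Y$ is joined by $\gtrsim\alpha^C|E||E'|$ paths of length three.
\item \emph{The Ruzsa and Pl\"unnecke--Ruzsa inequalities} \cite{Ruz,TV}:
\begin{equation}\label{eq:ruzsa}
|X|\,|Y_1-Y_2|\le|X+Y_1|\,|X+Y_2|,\qquad|X|^{h-1}|Y_1+\cdots+Y_h|\le\prod_{i=1}^h|X+Y_i| .
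\end{equation}
\end{itemize}
Both pass from finite sets to Lebesgue measure by approximation with unions of small cubes. The first then holds for bounded open $\mathcal G,E,E'$, with $X,Y$ compact, and the second holds for compact sets.

\begin{proof}[Proof of Proposition \ref{prop:single}]
We may assume that the $g_j$ are Schwartz functions and that $\varepsilon=|\Phi(g)|>0$. Write $U\lessapprox V$ for $U\lesssim\varepsilon^{-C}V$. We must show that $1\lessapprox\delta$.

\smallskip\noindent\emph{Step 1: passing to phase space.}
Put
\[
W_j(y,\eta)=\int g_j(x+y)\overline{g_j(x)}e(-x\cdot\eta)\,dx,
\]
so that $\|W_j\|_\infty\le1$ and $\|W_j\|_2\le1$. Let $\cL\subset(\R^{2d})^N$ be the space of tuples $z_j=(\ell_j(v),\xi_j)$ with $v\in(\R^d)^k$ and $\xi\in\Gamma$. Any $k$ of the $z_j$ are coordinates on $\cL$. For a splitting $A,B$ we have
\[
z_j=\sum_{i\in A}D_{ji}z_i,\qquad D_{ji}(y,\eta)=(S_{ji}y,S'_{ji}\eta)\qquad(j\in B).
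\]
Write $|\Phi|^2$ as an integral over $u+v$ and $u$, and apply Fourier inversion in $u$. This gives
\begin{equation}\label{eq:phase}
|\Phi(g)|^2=\mathrm{const}\int_\cL\prod_jW_j(z_j).
\end{equation}

We first replace one $W_j$ by an integrable function. Take an index $*\notin\{j_0,j_1\}$ and a splitting with $*\in A$. Use the coordinates $x=\ell_*(u)$ and $w=(\ell_i(u))_{i\in A\setminus\{*\}}$, and put
\[
H(x,w)=\prod_{j\in B}g_j(\ell_j(u)),\qquad G(w)=\prod_{i\in A\setminus\{*\}}g_i(w_i),\qquad h(x)=\int H(x,w)G(w)\,dw .
\]
Then $\Phi=\mathrm{const}\int g_*h$, so $\|h\|_2\gtrsim\varepsilon$. Let $\Phi^{w}$ be the value of $\Phi$ when $g_*$ is replaced by $\overline{H(\cdot,w)}$. Since $\int\overline{G(w)}\Phi^w\,dw=\mathrm{const}\,\|h\|_2^2$, we have $\int|\Phi^w|^2dw\gtrsim\varepsilon^4$.

Apply \eqref{eq:phase} to $\Phi^w$ and integrate in $w$. The factor of index $*$ becomes
\[
\iint\overline{H(x+y,w)}H(x,w)e(-x\cdot\eta)\,dx\,dw=\mathrm{const}\prod_{j\in B}\overline{W_j(D_{j*}(y,\eta))},
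\]
as one sees by integrating in the variables $\ell_j(u)$, $j\in B$. From now on $W_*$ denotes this function. It satisfies $\|W_*\|_1+\|W_*\|_\infty\lesssim1$, and $\int_\cL\prod_j|W_j|\gtrsim\varepsilon^4$.

Let $E_j=\{|W_j|>\tau\}$, where $\tau$ is a small multiple of $\varepsilon^8$. For $j\ne*$, the part of the integral where $z_j\notin E_j$ is $O(\tau)$. To see this, divide the other $2k-2$ indices into two equal groups, attach $|W_*|^{1/2}$ to each group, and use Cauchy--Schwarz. The part where $z_*\notin E_*$ is $O(\tau^{1/2})$, because $\|W_*\mathbf 1_{E_*^c}\|_2\lesssim\tau^{1/2}$. Hence the bounded open sets $E_j$ and $\mathcal Z=\cL\cap\prod_jE_j$ satisfy
\[
|E_j|\lessapprox1,\qquad|\mathcal Z|\gtrapprox1 .
\]

The hypotheses on $g_{j_0}$ and $g_{j_1}$ bound the fibers of these sets. The Hausdorff--Young inequality gives $\|W_{j_0}(y,\cdot)\|_{(r/2)'}\le\|g_{j_0}\|_r^2\le1$. Plancherel's theorem gives $\|W_{j_1}(\cdot,\eta)\|_2\le\delta$. Therefore
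\begin{equation}\label{eq:fibers}
\sup_y|\{\eta:(y,\eta)\in E_{j_0}\}|\lessapprox1,\qquad\sup_\eta|\{y:(y,\eta)\in E_{j_1}\}|\lessapprox\delta^2 .
\end{equation}

\smallskip\noindent\emph{Step 2: finding a product set.}
Now take the splitting and the indices $i,i',j,j'$ of Lemma \ref{lem:cross}. Let $E_i^\flat$ be the open set of $z_i$ whose fiber in $\mathcal Z$ has measure greater than $|\mathcal Z|/(2|E_i|)$. At least half of $\mathcal Z$ lies over $E_i^\flat$. We can therefore fix the coordinates in $A\setminus\{i,i'\}$ so that the pairs $(z_i,z_{i'})\in E_i^\flat\times E_{i'}$ that complete to a point of $\mathcal Z$ form a graph $\mathcal G$ of measure $\gtrapprox1$. The lemma on paths gives compact sets $X\subset E_i^\flat$ and $Y\subset E_{i'}$ of measure $\gtrapprox1$.

On $\mathcal G$, the sum $D_{ji}z_i+D_{ji'}z_{i'}$ lies in a fixed translate $E$ of $E_j$. Each path of length three thus writes a point of $D_{ji}X+D_{ji'}Y$ as $e_1-e_2+e_3$ with $e_1,e_2,e_3\in E$. The pair $(e_1,e_3)$ is an invertible affine function of the two inner vertices. So $\mathbf 1_E*\mathbf 1_{-E}*\mathbf 1_E\gtrapprox1$ on this sumset. The same holds for $j'$, and we obtain
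\[
|D_{ji}X+D_{ji'}Y|\lessapprox1,\qquad|D_{j'i}X+D_{j'i'}Y|\lessapprox1 .
\]

For compact sets of measure $\gtrapprox1$, write $X_1\sim X_2$ if $|X_1+X_2|\lessapprox1$. This relation is preserved by fixed invertible linear maps. By \eqref{eq:ruzsa}, $X_0\sim X_1$ and $X_0\sim X_2$ imply $X_1\sim\pm X_2$. Eliminating $Y$ gives $X\sim RX$, where $R(y,\eta)=(\rho y,\rho'\eta)$. It follows that $X\sim\pm R^lX$ for each fixed $l\ge0$.

Let $\wp$ be the polynomial of Lemma \ref{lem:cross}. The set $\wp(R)X$ lies in a sum of $O(1)$ sets $\pm R^lX$, so $|X+\wp(R)X|\lessapprox1$ by \eqref{eq:ruzsa}. But $\wp(R)$ is a nonzero multiple of the projection onto one of the two factors of $\R^d\times\R^d$. By Fubini's theorem, the projections $X',X''$ of $X$ onto the $y$ and $\eta$ variables satisfy
\begin{equation}\label{eq:product}
|X'|\,|X''|\lessapprox1 .
\end{equation}

\smallskip\noindent\emph{Step 3: conclusion.}
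We claim that each $E_l$ meets some set $D(X'\times X'')+z$ in measure $\gtrapprox1$, where $D$ is one of finitely many fixed invertible diagonal maps. This is clear for $l=i$. For $l\ne i$, recall that $X\subset E_i^\flat$, so the part of $\mathcal Z$ over $X$ has measure $\gtrapprox1$. Fix $k-1$ coordinates other than $z_i$ and $z_l$ so that the admissible $z_i\in X$ still have measure $\gtrapprox1$. Then $z_l=Dz_i+z$, which proves the claim.

Taking $l=j_0$ and $l=j_1$ and using \eqref{eq:fibers}, we get $1\lessapprox|X'|$ and $1\lessapprox\delta^2|X''|$. By \eqref{eq:product}, $1\lessapprox\delta^2$.
\end{proof}

We transfer these bounds to $\lambda_I$. Write $\Psi_I(u)=\tilde\Psi_I(u)\prod_j\theta(\ell_j(u))^2$. The functions $\tilde\Psi_I$ are again bounded in the Schwartz space. Expand $\tilde\Psi_I$ into characters, each of which is a product of characters of the $\ell_j(u)$. Then $\lambda_I(h)$ is an integral, against a measure of bounded mass, of values of $\Phi$ at modulations of the functions $\theta^2h_j^I$. Hence
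\begin{equation}\label{eq:L2}
|\lambda_I(h)|\lesssim\prod_j\|h_j\|_I .
\end{equation}
Suppose also that $h_{j_1}$ is a sum of pieces $(f_{j_1})_P$ of level greater than $a$, and that $j_0\ne j_1$. Then \eqref{eq:pieces}, Lemma \ref{lem:size} and Proposition \ref{prop:single} give
\begin{equation}\label{eq:gain}
|\lambda_I(h)|\lesssim2^{-ca}\big(\|h_{j_0}\|_I+\|\theta h_{j_0}^I\|_r\big)\prod_{j\ne j_0,j_1}\|h_j\|_I .
\end{equation}

\subsection{The interactions above a point}\label{sec:count}

From now on a tile is called central or lacunary with reference to its own top $T(P)$, unless another top is named. We say that $P$ lies \emph{over} $x$ if $x\in I_P$. Let $\mathcal N_{j,a}(x)$ be the number of $T\in\mathcal F_{j,a}$ with $x\in J_T$. Let $\mathcal E_{j,a}(x)$ be the sum of $F_j(P)^2$ over the lacunary $j$-tiles of level $a$ over $x$. By Lemma \ref{lem:size}, both $2^{-2a}\mathcal N_{j,a}$ and $\mathcal E_{j,a}$ have integral $O(|I_0|)$. So there is $G\subset I_0$, with $|G|\ge\frac34|I_0|$, on which
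\begin{equation}\label{eq:good}
2^{-2a}\mathcal N_{j,a}(x)+\mathcal E_{j,a}(x)\lesssim(1+a)^2\qquad\text{for all }j,a .
\end{equation}
In particular, a point of $G$ lies in $O(2^{3b})$ cubes $J_T$ of tops of level at most $b$. A cube that meets $G$ therefore carries $O(2^{3b})$ tiles of level at most $b$.

\begin{proposition}\label{prop:count}
Let $x\in G$, let $m,Q\ge2$ be integers, and consider only tiles over $x$ of level at most $m$. There is a set $\cS$ of $O(m^CQ^C)$ scales, and for each $j$ a set of $j$-tiles called \emph{light}, such that:
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item $\sum_{P\text{ light}}F_j(P)^2\lesssim m^C$;
\item the sum of $\prod_jF_j(P_j)$, over the resonant tuples with scale outside $\cS$ and at most one light tile, is $O(m^CQ^{-1/2})$.
\end{enumerate}
\end{proposition}

For a finite list $g_1,\ldots,g_l$ of vectors, its $\Span$ is the set of sums $\sum_i\epsilon_ig_i$ with $\epsilon_i\in\{0,\pm1\}$. The list is \emph{dissociated} if no nontrivial such sum vanishes. Rudin's inequality \cite[Lemma 4.33]{TV} states that $\|\hat{\mathbf 1}_E\|_{L^\sigma(\mathbb T^d)}\lesssim(\sigma\,\#E)^{1/2}$ for dissociated $E\subset\Z^d$ and $\sigma\ge2$. Let $U,V\ge0$ be functions on $\Z^d$, with $U$ supported on $O(2^{3m})$ points, and take $\sigma=m+2$. Then $\|\hat U\|_{2\sigma/(\sigma-2)}\lesssim\|U\|_2$, by interpolation between $L^2$ and $L^\infty$. H\"older's inequality gives
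\begin{equation}\label{eq:rudin}
\sum_{z\in E}(U*V)(z-z_0)\lesssim(m\,\#E)^{1/2}\|U\|_2\|V\|_2\qquad\text{for all }z_0\in\Z^d .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:count}]
Let $\cT$ be the disjoint union, over $j$ and $a\le m$, of the tops $T\in\mathcal F_{j,a}$ with $x\in J_T$. Then $\#\cT\lesssim2^{3m}$.

An \emph{atom} is either a top $T\in\cT$ of level $a$, with position $\xi_T$ and weight $w(T)=2^{-a}$, or a lacunary $j$-tile $P=(I,\nu)$, with position $\nu$ and weight $w(P)=F_j(P)$. The atom of a central tile is its top, and the atom of a lacunary tile is the tile itself. Thus a tile is within $3\cdot2^s$ of the position of its atom $\alpha$, and $F_j(P)\lesssim w(\alpha)$. Each atom belongs to $O(1)$ tiles at each scale. By \eqref{eq:good}, $\sum_\alpha w(\alpha)^2\lesssim m^3$. We write $\mu$ for the measure $w^2$ on $\cT$.

\smallskip\noindent\emph{Step 1: extracting the structured frequencies.}
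Put $D=Q^4$. Call $V\subset\cT$ \emph{$s$-thin} if all its positions are within $2^s$ of the $\Span$ of some list of at most $D$ vectors. Start with $U=\cT$, and run through the scales of $\cD$ in increasing order. At scale $s$, as long as $U$ has an $s$-thin subset of mass at least $1/Q$, delete that subset and record its list. Let $U(s)$ be what remains after scale $s$. There are $O(m^3Q)$ deletions in all. Let $\Sigma_0$ be the $\Span$ of all the recorded vectors. Every top outside $U(s)$ is within $2^s$ of $\Sigma_0$.

On $\Gamma$, each coordinate is a linear combination of any $k$ coordinates. Multiply the recorded vectors by all the coefficients that occur in this way, keeping repetitions, and let $\Sigma$ be the $\Span$ of the resulting list. If $\zeta\in\Gamma$ has $k$ coordinates in $\Sigma_0$, then all its coordinates are in $\Sigma$.

Let $\cS$ be the set of $s$ for which
\[
2^s\le\Big|\pi_{j_0}\sum_j\sigma_j\ell_j\Big|\le C_22^s\qquad\text{for some }j_0\text{ and some }\sigma_1,\ldots,\sigma_N\in\Sigma,
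\]
where $C_2$ is a large multiple of $C_0$. For fixed $j_0$, these vectors lie in the $\Span$ of a list of length $l\lesssim m^3QD$. If $h$ of them have norms increasing by factors of at least $3$, then their subset sums are distinct. So $2^h\le(2h+1)^l$, and $h\lesssim l^2$. Hence $\#\cS\lesssim m^CQ^C$. By \eqref{eq:res},
\begin{equation}\label{eq:inS}
\text{if $N-1$ tiles of a resonant tuple are within $4\cdot2^s$ of $\Sigma$, then $s\in\cS$.}
\end{equation}

\smallskip\noindent\emph{Step 2: the light tiles.}
Let $n(\xi,R)$ be the number of tops in $\cT$ within distance $R$ of $\xi$, and put $C_3=C_1+4$. A tile of scale $s$ with top $T$ is \emph{light} if at least one of the following holds:
\[
\text{it is lacunary;}\qquad n(\xi_T,C_32^s)\ge2n(\xi_T,2^s);\qquad2^s\le\dist(\xi_T,\Sigma)\le C_32^s .
\]
For a given top, the second condition holds at $O(m)$ scales and the third at $O(1)$ scales. This proves (i). Call a tuple \emph{relevant} if it occurs in the sum in (ii). We need two properties of these tuples.

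\smallskip
(a) \emph{At least two non-light tiles of a relevant tuple have their tops in $U(s)$.} Otherwise, at least $N-2\geq k$ central tiles are within $4\cdot2^s$ of $\Sigma_0$. By Lemma \ref{lem:res}, all the tiles are then within $C_12^s$ of $\Sigma$. So the top of each non-light tile is within $C_32^s$ of $\Sigma$, and hence within $2^s$ of $\Sigma$. This contradicts \eqref{eq:inS}.

\smallskip
(b) \emph{Prescribing the atoms at any $k$ indices leaves $O(m)$ relevant tuples.} There are $O(1)$ such tuples at each scale, so we count scales. If one prescribed atom is a tile, the scale is determined. Otherwise the $k$ prescribed tops determine a point $\zeta\in\Gamma$. By Lemma \ref{lem:res}, some other index $j$ carries a non-light tile whose top $T$ satisfies $7\cdot2^s\le|\xi_T-\zeta_j|\le(C_1+3)2^s$. The balls of radius $2^s$ about $\xi_T$ and $\zeta_j$ are disjoint, and each lies within $C_32^s$ of both centers. Since the tile is not light,
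\[
n(\zeta_j,2^s)+n(\xi_T,2^s)\le n(\xi_T,C_32^s)<2n(\xi_T,2^s).
\]
Consequently $n(\zeta_j,C_32^s)\ge n(\zeta_j,2^s)+n(\xi_T,2^s)\ge2n(\zeta_j,2^s)+1$. As $\#\cT\lesssim2^{3m}$, this can happen at only $O(m)$ scales.

\smallskip\noindent\emph{Step 3: the unstructured frequencies.}
Divide the scales into $O(m^3Q)$ intervals, called \emph{windows}, on each of which $U(s)$ is a constant set $U$. Fix a window with largest scale $s^*$, and write $[\xi]=\lfloor2^{-s^*}\xi\rfloor\in\Z^d$.

Start with the weight $\mu$ on $U$. Suppose that the support of the current weight contains a set $E$ of $D$ tops whose points $[\xi_T]$ form a dissociated list. Subtract the largest multiple $\beta_E\mathbf 1_E$ that keeps the weight nonnegative, and repeat. Let $U^\flat$ be the final support. A maximal dissociated list among its points $[\xi_T]$ has fewer than $D$ members, and its $\Span$ contains all these points. So $U^\flat$ is $s^*$-thin, and
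\begin{equation}\label{eq:blocks}
\mu(U^\flat)<1/Q,\qquad\mu=\sum_E\beta_E\mathbf 1_E\ \text{ on }U\setminus U^\flat,\qquad\sum_E\beta_E\lesssim m^3/D .
\end{equation}

By (a), each relevant tuple falls in one of two cases, where $U$ and $U^\flat$ refer to the window containing its scale. We may fix the indices involved. Let $\alpha_1,\ldots,\alpha_N$ be the atoms of the tuple.

\smallskip
\emph{Case 1: two atoms lie in $U^\flat$.} Take a splitting $A,B$ with both indices in $A$. By Cauchy--Schwarz and (b),
\[
\Big(\sum\prod_jw(\alpha_j)\Big)^2\le\Big(\sum\prod_{j\in A}w(\alpha_j)^2\Big)\Big(\sum\prod_{j\in B}w(\alpha_j)^2\Big)
\lesssim m^C\sum_{\text{windows}}\mu(U^\flat)^2\lesssim m^C/Q .
\]

\emph{Case 2: some atom $\alpha_i=T$ lies in $U\setminus U^\flat$.} Partition the indices into $A'$, $B'$ and $\{p,q\}$, with $i\in A'$ and $\#A'=\#B'=k-1$. By Cauchy--Schwarz, the sum over these tuples is at most $(Z_{A'}Z_{B'})^{1/2}$, where
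\[
Z_{A'}=\sum w(\alpha_p)w(\alpha_q)\prod_{j\in A'}w(\alpha_j)^2
\]
and $Z_{B'}$ is defined likewise. Once the atoms on $A'$, or on $B'$, are fixed, the tuples are the edges of a bipartite multigraph on the pairs $(\alpha_p,\alpha_q)$. By (b) its degrees are $O(m)$. So for any two sets $V_p,V_q$ of atoms,
\begin{equation}\label{eq:schur}
\sum_{\text{edges in }V_p\times V_q}w(\alpha_p)w(\alpha_q)\lesssim m\,\|w\|_{\ell^2(V_p)}\|w\|_{\ell^2(V_q)} .
\end{equation}
In particular $Z_{B'}\lesssim m^C$.

To estimate $Z_{A'}$, fix a window and the atoms on $A'\setminus\{i\}$. On $\Gamma$, the $i$th coordinate is a linear combination of the $k$ coordinates in $\{p,q\}\cup A'\setminus\{i\}$. The positions $\xi_\alpha$ of the atoms of a resonant tuple satisfy this relation up to $O(2^s)$, and $s\le s^*$. Hence
\[
[\xi_T]=[c_p\xi_{\alpha_p}]+[c_q\xi_{\alpha_q}]+z_0+O(1),
\]
with fixed scalars $c_p,c_q$ and fixed $z_0\in\Z^d$.

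Let $U_p(z)$ be the $\ell^2$ norm of $w$ on the atoms $\alpha_p$ that occur in this window and satisfy $[c_p\xi_{\alpha_p}]=z$. Define $U_q$ in the same way. Each such atom is within $C_12^{s^*}$ of a top, so $U_p$ is supported on $O(2^{3m})$ points. For fixed $T$, \eqref{eq:schur} bounds the sum of $w(\alpha_p)w(\alpha_q)$ by a constant times
\[
m\sum_{|z|\lesssim1}(U_p*U_q)([\xi_T]-z_0-z).
\]
Multiply by $\mu(T)$ and sum over $T\in U\setminus U^\flat$. By \eqref{eq:blocks} and \eqref{eq:rudin}, the result is $O(m^CD^{-1/2})$. Summing over the other atoms on $A'$ and over the windows gives $Z_{A'}\lesssim m^CQD^{-1/2}=m^C/Q$. This proves (ii).
\end{proof}

\subsection{The local estimate}\label{sec:local}

Fix an integer $L\geq2$ with $cL\ge4$, where $c$ is the exponent in \eqref{eq:gain}. For $a>0$ and a cube $I$, let $f_j^{[a]}$ be the sum of the pieces $(f_j)_P$ with $I_P=I$ and level at most $aL^j$. We suppress the dependence on $I$. By \eqref{eq:pieces} and Lemma \ref{lem:size}, every sum of pieces has $\|\cdot\|_I\lesssim1$. The cutoffs differ from one function to the next because these sums need not be bounded in $L^r$.

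\begin{lemma}\label{lem:replace}
Let $I\in\cD$ meet $G$, and let $S$ be a set of at most two indices. For arbitrary functions $h_j$, $j\in S$,
\[
\big|\lambda_I(h_S,f^{[a]}_{S^c})-\lambda_I(h_S,f_{S^c})\big|\lesssim2^{-a}\prod_{j\in S}\|h_j\|_I .
\]
\end{lemma}

\begin{proof}
Let $j^-<j^+$ be the smallest and largest indices outside $S$. First replace $f^{[a]}_{j^+}$ by $f_{j^+}$. The function $f_{j^-}^{[a]}$ has $O(2^{3aL^{j^-}})$ pieces. By \eqref{eq:pieces} and \eqref{eq:gain} with $j_0=j^-$, the error is at most a constant times $2^{3aL^{j^-}-caL^{j^+}}\prod_{S}\|h_j\|_I$, and the exponent is at most $-a$. Then replace the other functions one at a time, using \eqref{eq:gain} with $j_0=j^+$ and $\|\theta f_{j^+}^I\|_r\lesssim1$.
\end{proof}

Tuples with very unequal levels are handled by the usual counting argument, in a crude form. For $a,b>0$, consider the resonant tuples over $x$ in which $N-2$ tiles have level at most $b$ and another tile has level greater than $a$. Let $\mathcal R_{a,b}(x)$ be the sum of $\prod_jF_j(P_j)$ over these tuples.

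\begin{lemma}\label{lem:crude}
We have $\int_G\mathcal R_{a,b}\lesssim2^{Cb-a}|I_0|$.
\end{lemma}

\begin{proof}
Fix the indices involved, and call the $N-2$ tiles low. Suppose first that two low tiles are lacunary. For a cube $I$ meeting $G$, there are $O(2^{Cb})$ choices of the low tiles, and they determine the tuple up to $O(1)$ choices. Each tuple contributes at most a constant times $2^{-a}$ times the sum of $F_j(P_j)^2$ over those two tiles. By \eqref{eq:good}, the total over $I\ni x$ is $O(2^{Cb-a})$ for $x\in G$.

Otherwise at least $N-3\ge k$ low tiles are central. Fix the tops of $k$ of them. These determine a point $\zeta\in\Gamma$, and the intersection $J$ of their cubes is one of those cubes. By Lemma \ref{lem:res}, each $I\subset J$ carries $O(1)$ such tuples. In each of them, two of the tiles $P_j$ are lacunary for the tops $(J,\zeta_j)$. Apply Cauchy--Schwarz and Lemma \ref{lem:size}(i) to these two, and the pointwise bounds to the others. This gives $\sum|I|\prod_jF_j(P_j)\lesssim2^{-a}|J|$.

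Only cubes $J$ that meet $G$ matter. Given the top with cube $J$, there are then $O(2^{Cb})$ choices for the other $k-1$ tops. Summing with Lemma \ref{lem:size}(ii) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
For $a=1,2,4,\ldots$ put $\Delta_I^a=\lambda_I(f^{[2a]})-\lambda_I(f^{[a]})$. Then $\lambda_I(f)=\lambda_I(f^{[1]})+\sum_a\Delta_I^a$, a finite sum. Let $\kappa>0$ be small. Fix $a$ and $x\in G$, and apply Proposition \ref{prop:count} with
\[
m=2aL^N,\qquad Q=\lceil2^{\kappa a}\rceil .
\]
For $I\ni x$, let $e_I^2$ be the sum of $F_j(P)^2$ over all $j$ and all light tiles with cube $I$. Then $\sum_{I\ni x}e_I^2\lesssim a^C$.

Call $I\ni x$ exceptional if its scale is in $\cS$ or if $e_I>1/Q$. There are $O(a^CQ^C)$ exceptional cubes. For each of them, Lemma \ref{lem:replace} with $S=\emptyset$ gives $|\Delta_I^a|\lesssim2^{-a}$.

For the other cubes, expand both terms of $\Delta_I^a$ into resonant tuples. By \eqref{eq:L2} and Proposition \ref{prop:count}(ii), the tuples with at most one light tile contribute $O(a^CQ^{-1/2})$ in total. For the rest we use the identity
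\[
\mathbf 1_{\{\text{at least two light tiles}\}}=\sum_{\#S\ge2}(-1)^{\#S}(\#S-1)\prod_{j\in S}\mathbf 1_{\{P_j\text{ light}\}} .
\]
Let $l_j^{[a]}$ be the sum of the light pieces of $f_j^{[a]}$, so that $\|l_j^{[a]}\|_I\lesssim e_I$. We have to estimate
\begin{equation}\label{eq:lights}
\lambda_I\big(l_S^{[2a]},f_{S^c}^{[2a]}\big)-\lambda_I\big(l_S^{[a]},f_{S^c}^{[a]}\big),\qquad\#S\ge2 .
\end{equation}

If $\#S\ge3$, then \eqref{eq:L2} bounds \eqref{eq:lights} by $O(e_I^3)$, which is $O(e_I^2/Q)$. If $\#S=2$, use Lemma \ref{lem:replace} to replace the functions outside $S$ by $f^{[\kappa a]}_{S^c}$ in both terms. The error is $O(2^{-\kappa a}e_I^2)$. What remains of \eqref{eq:lights} is a sum over tuples in which the tiles outside $S$ have level at most $\kappa aL^N$ and a tile in $S$ has level greater than $a$. Altogether,
\[
\sum_{I\ni x}|\Delta_I^a|\lesssim a^C\big(Q^C2^{-a}+Q^{-1/2}+2^{-\kappa a}\big)+\mathcal R_{a,\kappa aL^N}(x).
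\]
The exponents $C$ here and in Lemma \ref{lem:crude} do not depend on $\kappa$. So for small $\kappa$, the integral of the right side over $G$ is $O(2^{-c'a}|I_0|)$ with $c'>0$. This is summable in $a$.

The same splitting applies to $\lambda_I(f^{[1]})$, with $m=L^N$ and $Q=2$. Using only \eqref{eq:L2} for the exceptional cubes and for the terms with two or more light tiles, it gives $\sum_{I\ni x}|\lambda_I(f^{[1]})|\lesssim1$ on $G$. We conclude that $\int_G\sum_{I\ni x}|\lambda_I(f)|\,dx\lesssim|I_0|$. Since $|G|\ge\frac34|I_0|$, there is a constant $C_*$ such that
\[
\Big|\Big\{x\in I_0:\sum_{I\in\cD,\ I\ni x}|\lambda_I(f)|>C_*\Big\}\Big|\le\tfrac12|I_0| .
\]

Let $I_1,I_2,\ldots$ be the maximal cubes $I\in\cD$ with $\sum_{I'\in\cD,\ I'\supset I}|\lambda_{I'}(f)|>C_*$. Their total measure is at most $\frac12|I_0|$. The cubes of $\cD$ contained in none of them contribute at most $C_*|I_0|$ to $\sum|I||\lambda_I(f)|$. Each $I_i$ satisfies the hypothesis made on $I_0$, so the argument can be repeated inside it. Summing the geometric series gives the bound $2C_*|I_0|$.
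\end{proof}

\subsection{Two closing remarks}\label{sec:remarks}

\subsubsection{Irrational coefficients}
Theorems \ref{thm:main}, \ref{thm:FS} and \ref{thm:app} hold, with the same proof, for every real non-degenerate system of critical rank $k\ge3$ that satisfies the conclusion of Lemma \ref{lem:cross}. For instance, it is enough that one pair of cross-ratios \eqref{eq:cross} consists of algebraic numbers that are not Galois conjugates. Manners \cite{Man1} has shown that single-scale estimates of this kind do depend on the arithmetic of the coefficients.

\subsubsection{General symbols}
\begin{proof}[Proof of Proposition \ref{prop:symbol}]
Choose $c\in\Gamma$ with all $c_j\ne0$. For large $R$ let $\hat f_j(\xi)=e(-\xi^2/(2c_j))\exp(-\xi^2/R^2)$. Each $|f_j|$ is a Gaussian of height $\approx1$ and width $\approx R$, so $\prod_j\|f_j\|_{p_j}\approx R$.

Let $H=\{\sum_j\xi_j=0\}$, which has dimension $n$, and let $\omega\in H$ be a unit normal to $\Gamma$. For each $s$ with $R^{-1}\le2^s\le1$, take a maximal $2^s$-separated set of points
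\[
yc+v+2^s\omega,\qquad|y|\le R,\quad v\in\Gamma\cap c^\perp,\quad|v|\le2^{-s}.
\]
There are $\approx R2^{-s}2^{-2s(k-1)}=R2^{-sn}$ of them. At these points the gradient of $\sum_j\xi_j^2/(2c_j)$ along $H$ is $O(2^{-s})$. So this phase is nearly constant on the surrounding balls of radius $\epsilon2^s$, for a small fixed $\epsilon$, and these balls are disjoint.

Put a smooth bump on each ball, multiplied by the unimodular constant that cancels the phase at its center. The sum $m_R$ satisfies the symbol estimates uniformly in $R$. Each ball contributes $\gtrsim2^{sn}$ to the real part of $\int_Hm_R\prod_j\hat f_j$, so this integral has size $\gtrsim R\log R$. The uniform boundedness principle, on the Fr\'echet space of symbols, gives a single unbounded symbol.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Sparse domination and $L^p$ estimates}

\begin{proof}[Proof of Theorems \ref{thm:FS} and \ref{thm:main}]
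Let $\cD$ be any finite family of dyadic cubes, and let $J$ be one of its maximal cubes. For $I\subset J$,
\[
(\ave_I^rf)^r\lesssim\inf_IM(|f|^r\mathbf 1_{3J})+(\ave_J^rf)^r,
\]
where $M$ is the Hardy--Littlewood maximal operator. Consider the maximal dyadic cubes $I\subset J$ for which $\ave_I^rf_j>C\ave_J^rf_j$ for some $j$. If $C$ is large, the weak $(1,1)$ inequality shows that their total measure is at most $\frac12|J|$.

After normalizing the $f_j$, Theorem \ref{thm:local} applies to the cubes of $\cD$ inside $J$ that lie in none of these stopping cubes. We repeat the construction in each stopping cube. This gives a family $\mathcal J$ of cubes, with pairwise disjoint subsets $E_J\subset J$ satisfying $|E_J|\ge\frac12|J|$, such that
\[
\sum_{I\in\cD}|I|\,|\lambda_I(f)|\lesssim\sum_{J\in\mathcal J}|J|\prod_j\ave_J^rf_j\lesssim\int\mathcal M_r(f_1,\ldots,f_N).
\]
Taking the supremum over $\cD$ proves Theorem \ref{thm:FS}.

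For Theorem \ref{thm:main}, take $2<r<\min_jp_j$ and put $M_rf=(M|f|^r)^{1/r}$. Then $\mathcal M_r(f_1,\ldots,f_N)\lesssim\prod_jM_rf_j$. H\"older's inequality, the maximal theorem and duality finish the proof.
\end{proof}

\subsection{Mixed-norm and Brascamp--Lieb inequalities}

\begin{proof}[Proof of Theorem \ref{thm:app}]
Take $r>2$ smaller than all the exponents involved. The mixed-norm maximal theorem of Benea and Muscalu \cite[Theorem 13]{BM} states, in particular, that
\[
\|\mathcal M_r(f_1,\ldots,f_N)\|_{L^1_{\R^d}L^1_{\mathcal W}}\lesssim\prod_j\|f_j\|_{L^{P_j}_{\R^d}L^{R_j}_{\mathcal W}}
\]
when $r<P_j,R_j\le\infty$ and $\sum_j1/P_j=\sum_j1/R_j=1$. Integrating Theorem \ref{thm:FS} in $w$ gives (i).

For (ii) we follow \cite[Section 4.3]{BM}. Integration along $\ker L_j$ shows that $M_r(f_j\circ L_j)\lesssim(M_rf_j)\circ L_j$. By Theorem \ref{thm:FS}, the form is therefore bounded by a constant times $\int\prod_j(M_rf_j)\circ L_j$. The conditions in (ii) are those under which the Brascamp--Lieb inequality $\int\prod_j|g_j\circ L_j|\lesssim\prod_j\|g_j\|_{p_j}$ holds \cite{BCCT}. Apply it to $g_j=M_rf_j$ and use the maximal theorem.
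\end{proof}

\begin{thebibliography}{BCCT}

\bibitem[AD]{AD} S. Arunachalam and A. Dutt, \emph{Polynomial-time tolerant testing stabilizer states}, arXiv:2408.06289.

\bibitem[BM]{BM} C. Benea and C. Muscalu, \emph{Mixed-norm estimates via the helicoidal method}, arXiv:2007.01080.

\bibitem[BCCT]{BCCT} J. Bennett, A. Carbery, M. Christ and T. Tao, \emph{The Brascamp--Lieb inequalities: finiteness, structure and extremals}, Geom. Funct. Anal. 17 (2008), 1343--1415.

\bibitem[Ch]{Ch} M.-C. Chang, \emph{A polynomial bound in Freiman's theorem}, Duke Math. J. 113 (2002), 399--419.

\bibitem[DPT]{DPT} C. Demeter, M. Pramanik and C. Thiele, \emph{Multilinear singular operators with fractional rank}, Pacific J. Math. 246 (2010), 293--324.

\bibitem[DKT]{DKT} P. Durcik, V. Kova\v c and C. Thiele, \emph{Power-type cancellation for the simplex Hilbert transform}, J. Anal. Math. 139 (2019), 67--82.

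\bibitem[GW]{GW} W. T. Gowers and J. Wolf, \emph{The true complexity of a system of linear equations}, Proc. Lond. Math. Soc. 100 (2010), 155--176.

\bibitem[Hu]{Hu} B. Hu, \emph{Sparse domination and an extended $L^p$ range for the trilinear Hilbert transform}, arXiv:2610.39096.

\bibitem[Ke]{Kes} R. Kesler, \emph{Unboundedness theorems for symbols adapted to large subspaces}, arXiv:1609.05954.

\bibitem[LT]{LT} M. Lacey and C. Thiele, \emph{$L^p$ estimates on the bilinear Hilbert transform for $2<p<\infty$}, Ann. of Math. 146 (1997), 693--724.

\bibitem[Ma1]{Man1} F. Manners, \emph{Good bounds in certain systems of true complexity one}, Discrete Anal. 2018:21.

\bibitem[Ma2]{Man2} F. Manners, \emph{True complexity and iterated Cauchy--Schwarz}, arXiv:2109.05731.

\bibitem[MTT]{MTT} C. Muscalu, T. Tao and C. Thiele, \emph{Multi-linear operators given by singular multipliers}, J. Amer. Math. Soc. 15 (2002), 469--496.

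\bibitem[OAI]{OAI} OpenAI, \emph{An $L^3$ bound for the trilinear Hilbert transform}, preprint, October 2026, github.com/openai/math.

\bibitem[Ru]{Ruz} I. Z. Ruzsa, \emph{An application of graph theory to additive number theory}, Scientia Ser. A 3 (1989), 97--109.

\bibitem[SY]{SY} I. D. Shkredov and S. Yekhanin, \emph{Sets with large additive energy and symmetric sets}, J. Combin. Theory Ser. A 118 (2011), 1086--1093.

\bibitem[Ta]{Tao} T. Tao, \emph{Cancellation for the multilinear Hilbert transform}, Collect. Math. 67 (2016), 191--206.

\bibitem[TV]{TV} T. Tao and V. Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.

\end{thebibliography}

\end{document}
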